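\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\one}{\mathbf 1}
\newcommand{\ep}{\epsilon}

\begin{document}

\title{The unitary dual of $Sp(p,q)$ and $SO^*(2n)$\\ at integral infinitesimal character}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify the irreducible unitary representations of $Sp(p,q)$ and $SO^*(2n)$ with integral infinitesimal character, in every rank and with no regularity assumption. Each is cohomologically induced, in the weakly fair range, from unitary characters and a special unipotent representation. This proves a conjecture of Barbasch and Trapa. The same description applies to the integral part of every unitary representation of these groups with real infinitesimal character.

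The proof expands characters as Laurent polynomials in Speh representations. Intertwining operators show that a unitary representation has only simple poles, and we show that simple poles force the expansion to be a sum over the states of a six-vertex model.
\end{abstract}

\section{Introduction}\label{sec:intro}

The fundamental parallelepiped inequality reduces the unitary dual problem to a small region of infinitesimal characters. It was proved for minimal principal series of split exceptional groups by Miller \cite{Mi}, and in general by Davis and Mason-Brown \cite{DM}. It does not say which representations in that region are unitary. For a single group this can in principle be computed \cite{ALTV}, but an infinite family requires a theorem. We give one at all integral infinitesimal characters for the two quaternionic families.

Let $G$ be $Sp(p,q)$ with $p+q=n$, or $SO^*(2n)$. Call an infinitesimal character \emph{integral} if it lies in $\Z^n$. A $\theta$-stable parabolic subalgebra has Levi subgroup
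\begin{equation}\label{levi}
U(r_1,s_1)\times\cdots\times U(r_k,s_k)\times G_0,
\end{equation}
with $G_0$ in the same family as $G$. A unitary character of $U(r_i,s_i)$ contributes a string of $r_i+s_i$ consecutive numbers to the infinitesimal character of the induced module. The weakly fair range is where the centers of these strings satisfy $m_1\ge\cdots\ge m_k\ge0$.

\begin{thm}[Classification]\label{thm:main}
An irreducible representation of $G$ with integral infinitesimal character is unitary if and only if it is cohomologically induced, in the weakly fair range, from a representation $\chi_1\otimes\cdots\otimes\chi_k\otimes\pi_0$ of a Levi subgroup (\ref{levi}), where the $\chi_i$ are unitary characters and $\pi_0$ is special unipotent.
\end{thm}

Barbasch and Trapa conjectured that such a list is exhaustive \cite[Conjecture~1.0.5, stated for $Sp(p,q)$]{BT}. They also proved that the representations $\pi_0$ are unitary, which gives the ``if'' direction. We prove more than exhaustion. Section~\ref{sec:ice} singles out an explicit family of inducing data which suffices. For each of them it shows that the induced module is zero or irreducible, decides which, and computes its character.

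The regular case of Theorem~\ref{thm:main} follows from work of Salamanca-Riba \cite{SR}. The parallel conjecture of Trapa and Vogan for $U(p,q)$ was verified in real rank two by Wong and Zhang \cite{WZ}. Atobe and M\'inguez \cite{AM} proved an analog for split $p$-adic symplectic and odd orthogonal groups.

The result also constrains the rest of the unitary dual. If $\pi$ is irreducible with real infinitesimal character, delete from its Langlands parameter the pieces whose infinitesimal character is not integral. What remains is the parameter of a representation $\pi_\Z$ of a smaller group.

\begin{thm}[The integral part]\label{thm:part}
If $\pi$ is unitary, then so is $\pi_\Z$. Hence $\pi_\Z$ is on the list of Theorem~\ref{thm:main}.
\end{thm}

We do not determine which non-integral parts can accompany a given $\pi_\Z$, so the full unitary dual of these groups is not settled here.

Parabolic induction from a Speh representation of $GL(k,\HH)$ is a linear operator on virtual characters. Once these operators are inverted, every character becomes a sum of monomials. Our main tool is the following criterion, whose terms are defined in Section~\ref{sec:ice}.

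\begin{thm}[Simple Pole Theorem]\label{thm:poles}
An irreducible representation of $G$ with integral infinitesimal character is unitary if and only if its Laurent expansion has at most simple poles.
\end{thm}

The idea of testing a unitary representation by inducing it together with Speh representations comes from Tadi\'c's work on $GL(n)$ \cite{Ta}, and is also the starting point of \cite{AM}. For our groups such induced representations were studied by Matumoto \cite{Ma}. Laurent expansions in the connected minors of a symmetric matrix are due to Kenyon and Pemantle \cite{KP}. Building a character from one monomial by local moves is modeled on the algorithm of Frenkel and Mukhin \cite{FM}.

Section~\ref{sec:background} collects the known results that we use. Section~\ref{sec:ice} constructs the Laurent expansion and the six-vertex model. Section~\ref{sec:poles} shows that unitary representations have simple poles. Section~\ref{sec:class} classifies the characters with simple poles and finishes the proofs.

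\section{Background and notation}\label{sec:background}

We write $\tau\rtimes\pi$ for normalized induction from a Levi subgroup $GL(k,\HH)\times G'$, and $\times$ for induction among the groups $GL(k,\HH)$. The twist $\tau[s]$ adds $s$ to each coordinate of the infinitesimal character. Since $G$ has equal rank, every irreducible module with real infinitesimal character is Hermitian. Unitarity is constant along a continuous family of irreducible Hermitian modules, and the constituents of a limit of unitary modules are unitary.

\subsection{Known results}

\noindent{\bf (A) Separation of classes.} Kazhdan--Lusztig--Vogan polynomials depend only on integral root data \cite{V82,ABV}. Hence the Grothendieck group, summed over the groups of one family, is a tensor product of factors indexed by the classes $\pm t+\Z$. The irreducibles are the tensor products of irreducibles. For $t\notin\frac12\Z$, the factor is the Grothendieck ring of the groups $GL(k,\HH)$ with infinitesimal character in $t+\Z$. The component of $\pi$ at $t=0$ is $\pi_\Z$.

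\medskip\noindent{\bf (B) The groups $GL(k,\HH)$.} Let $\one_j$ be the trivial representation of $GL(j,\HH)$. For $m\in\frac12\Z$ with $m\ge1$, let $S(m,k)$ be the Speh representation of $GL(k,\HH)$. Its infinitesimal character consists of the two strings of length $k$ centered at $\pm m$. Every product of representations
\[
S,\qquad \one_j,\qquad S[s]\times S[-s]\ \ (0<s<\tfrac12),\qquad \one_j[s]\times\one_j[-s]\ \ (0<s<1)
\]
is irreducible and unitary, and the last two families are not unitary just beyond their endpoints \cite{V86,BR}. In particular, every subproduct of such a product is irreducible.

The character of $S(m,k)$ is a determinant, and that of $\one_j$ is a Pfaffian, in the characters of $GL(1,\HH)$. The classical identities for determinants and Pfaffians give
\begin{equation}\label{Tsystem}
\begin{aligned}
S(m,k)[\tfrac12]\times S(m,k)[-\tfrac12]&=S(m,k+1)\times S(m,k-1)\\
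&\qquad+S(m+\tfrac12,k)\times S(m-\tfrac12,k),\\
\one_j[1]\times\one_j[-1]&=\one_{j+1}\times\one_{j-1}+S(1,2j).
\end{aligned}
\end{equation}
Here $S(\frac12,2j)=\one_j[\frac12]\times\one_j[-\frac12]$ and $S(\frac12,2j-1)=\one_j\times\one_{j-1}$, and factors of size zero are omitted. In each line the two summands lie in Jantzen layers of opposite parity, since otherwise the complementary series would continue.

\medskip\noindent{\bf (C) Cohomological induction.} Special unipotent representations of $G$ are unitary \cite{BT,BMSZ} and weakly unipotent \cite{BV85}. So for the data of Theorem~\ref{thm:main} the derived functors vanish outside the middle degree, where they are unitary \cite[Ch.~XII]{KV}.

Suppose in addition that $\pi_0$ is trivial, and that the moment map of $T^*(G_\C/Q)$ is birational onto a normal variety. Then $U(\mathfrak g)$ surjects onto the twisted differential operators on $G_\C/Q$, and the induced module is zero or irreducible \cite{BB,V88}.

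\medskip\noindent{\bf (D) Associated varieties.} For our groups, the associated variety of an irreducible module is the closure of one orbit, and the module is determined by this orbit and its annihilator (see \cite{Mc,BT}). Along its coherent family, the multiplicity of the orbit is a nonzero multiple of the Goldie rank polynomial \cite{Ch}. These polynomials are linearly independent, and each is homogeneous of degree $|\Delta_+|-\operatorname{GKdim}$. The associated variety of $\tau\rtimes\pi$ is obtained by real induction of orbits \cite{BV80,SV}.

\subsection{A Clifford module}

Let $M$ be the complexified Grothendieck group at integral infinitesimal character, summed over one family of groups. Let $1\in M$ be the representation of the trivial group.

For $a\in\Z$, let $e_a^+$ and $e_a^-$ be the Euler characteristics of cohomological induction from $U(1,0)\times G'$ and $U(0,1)\times G'$, with the character that contributes $a$. Choose their signs so that they produce modules when $a\gg0$.

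For $a+b>0$, let $x_{ab}$ be induction from the irreducible representation of $GL(1,\HH)$ with infinitesimal character $(a,-b)$. Extend the notation by $x_{-a,-b}=-x_{ab}$. Then $x_{ab}=x_{ba}$, and these operators commute with each other and with the $e^\pm_c$.

The Hecht--Schmid identities for the groups $U(r,s)$ with $r+s=2$ say that
\begin{equation}\label{clifford}
e_a^+e_b^-+e_b^-e_a^+=x_{ab},\qquad e_a^\pm e_b^\pm+e_b^\pm e_a^\pm=0 .
\end{equation}
In rank one we have
\begin{equation}\label{vacuum}
e_{-a}^\pm1=-e_a^\pm1\quad\text{for }Sp,\qquad\qquad e_{-a}^+1=e_a^-1\quad\text{for }SO^*.
\end{equation}

Let $M_N\subset M$ be the part whose coordinates have absolute value at most $N$. The standard modules are monomials in the $x_{ab}$ applied to ordered words in the $e_a^\pm$. By the Langlands classification, $M_N$ is therefore free over the polynomial ring in the $x_{ab}$ with $N\ge a\ge b$ and $a+b>0$. Its rank is $4^N$ for $Sp$ and $2\cdot4^N$ for $SO^*$.

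For an interval $I$ of integers, let $\omega_{I,s}$ be the coefficient of $t^s$ in the antisymmetrized product of the $e_a^++te_a^-$, $a\in I$. Up to sign, $\omega_{I,s}$ is cohomological induction from the character of $U(|I|-s,s)$ with string $I$. Indeed, the coherent family of that character is alternating. Up to a scalar there is only one alternating multilinear expression of this signature, because $x_{ab}$ is symmetric. The scalar is fixed by the coefficient $\pm1$ of a discrete series. We call $\omega_{I,s}$ a \emph{block} at $I$.

\section{Laurent expansions and ice states}\label{sec:ice}

\subsection{The lattice}

Fix $N$. A \emph{vertex} is an interval $[i,j]\subset[1-N,N]$ with $i+j\ge1$. We draw it in the column given by its center and the row given by its cardinality. Two vertices are \emph{adjacent} if they differ by one element. The vertices $z_j=[1-j,j]$ form the \emph{axis}, and all others are \emph{regular}. A vertex is \emph{interior} if its right endpoint is less than $N$.

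A \emph{face} is an interval $v=[i,j]\subset[1-N,N]$ with $i<j$ and $i+j\ge2$. Its top, bottom, left and right corners are
\[
[i,j],\qquad[i+1,j-1],\qquad[i,j-1],\qquad[i+1,j].
\]
A vertex is the bottom corner of its \emph{upper} face, the right corner of its \emph{left} face, and so on. Next to the axis lie the vertices $w_j=[2-j,j]$ and the faces $v_j=[1-j,j+1]$. The corners of $v_j$, in the order above, are $w_{j+1}$, $w_j$, $z_j$ and $[2-j,j+1]$. In place of a left face, $w_j$ has the \emph{site} $j$, which lies between $z_{j-1}$ and $z_j$. There is also a top site $N+1$.

We attach an induction operator to each vertex and face:
\begin{itemize}
\item $p_u$ is induction from $S(m,k)$, for the regular vertex $u$ with center $m$ and cardinality $k$;
\item $z_j$ also denotes induction from $\one_j[\frac12]$, and we put $p_{z_j}=z_j^2$;
\item $a_v$ is induction from $S(m,j-i)[\frac12]$, for the face $v=[i,j]$ with center $m$.
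\end{itemize}
We set $p_\emptyset=z_0=1$. Up to sign, $p_I$ is the principal minor of $(x_{ab})$ on $I$, and $a_v$ is the minor with rows $[i+1,j]$ and columns $[i,j-1]$. By (\ref{Tsystem}),
\begin{equation}\label{relations}
\begin{gathered}
a_v^2=p_{\rm top}\,p_{\rm bottom}+p_{\rm left}\,p_{\rm right},\\
p_u\cdot u[1]=a_{\rm upper}\,a_{\rm lower}+a_{\rm left}\,a_{\rm right},\qquad
z_j\cdot\one_j[\tfrac32]=z_{j+1}z_{j-1}+a_{v_j}.
\end{gathered}
\end{equation}
Here $u[1]$ is induction from $S(m,k)[1]$. We read $a_{\rm left}=z_jz_{j-1}$ if $u=w_j$, and $a_{\rm lower}=1$ if $k=1$.

Each $x_{ab}$ with $a>b$ occurs linearly in one $a_v$ or $z_j$, with a smaller $p$ or $z$ as its coefficient. Solving for the $x_{ab}$ one at a time shows that they lie in $\C[p^{\pm1},z^{\pm1},a]$, and that the $p_u$ and $z_j$ are algebraically independent. The square-free products of the $a_v$ are linearly independent over $\C(p,z)$, since their squares are distinct irreducible binomials.

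\subsection{Frames}

Extend scalars to a field containing all $x_{ab}$ and all $\sqrt{p_u}$. Let $V_I$ be the span of vectors $e_a$, $a\in I$, with the form $\langle e_a,e_b\rangle=x_{ab}$. The space $U=V_{[1-N,N]}$ is nondegenerate. Wedge and contraction on $\Lambda U$ satisfy (\ref{clifford}).

A maximal chain of vertices determines an orthonormal basis of $U$. We call its vectors \emph{modes}. A basis vector of $\Lambda U$ is then specified by saying which modes are occupied. The \emph{height} of a vertex $I$ in the chain is the number of occupied modes among the first $|I|$, minus the number of empty ones.

Start with the chain $w_1\subset z_1\subset w_2\subset\cdots\subset z_N$. Its modes $\alpha_j,\beta_j$, numbered $2j-1$ and $2j$, span a plane which we identify with site $j$.

The vectors $e_a+e_{-a}$ span an isotropic subspace $V^+$, and the vectors $e_a-e_{-a}$ span an isotropic subspace $V^-$. The radical of $V_{[1-j,j-1]}$ is spanned by a vector $\ell_j\in V^+$, which we normalize to have coefficient $1$ at $e_{1-j}$. It lies in site $j$. Let $\psi_j\in V^-$ be $e_j-e_{-j}$ plus earlier such vectors, chosen orthogonal to every $\ell_i$ with $i\ne j$.

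Up to a constant, $z_j$ is the determinant of the pairing between the first $j$ vectors of $V^+$ and of $V^-$. Hence $b_j=\langle\psi_j,\ell_j\rangle$ is a constant times $z_j/z_{j-1}$. Pairing $\ell_j$ with $\alpha_j$ shows that
\[
\ell_j=\text{const}\cdot z_j\,p_{w_j}^{-1/2}(\alpha_j+\sqrt{-1}\,\beta_j),
\]
for a suitable sign of $\beta_j$. Let $\ell_j^*$ be the isotropic vector in site $j$ dual to $\ell_j$. Then
\begin{equation}\label{psi}
\psi_j=b_j\ell_j^*-\ell_{j+1}+(b_j/b_{j-1})\,\ell_{j-1}.
\end{equation}
To see this, note that $\psi_j+\ell_{j+1}$ lies in the first $j$ sites. The remaining coefficients are forced by orthogonality to the $\ell_i$ and by the isotropy of $V^-$.

For $Sp$, send $1\in M_N$ to $\ell_1\wedge\cdots\wedge\ell_N\in\Lambda U$, letting $\ell_{N+1}$ act by zero. For $SO^*$, send it to
\[
(z_Nb_{N+1})^{-1}\textstyle\prod_{j\le N+1}(\psi_j^++\psi_j^-)\;\ell_1\wedge\cdots\wedge\ell_{N+1}.
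\]
In the second case we drop the term $\ell_{N+2}$ of (\ref{psi}). We keep only two states of site $N+1$, namely $\ell_{N+1}$ and the sum of the full and empty states. Both images satisfy (\ref{vacuum}) and generate the target. By a rank count, we obtain an isomorphism with $M_N$ after extension of scalars.

\subsection{Data and their states}

A \emph{datum} consists of the following:
\begin{itemize}
\item a set of \emph{idle} sites, the other sites being \emph{active};
\item a \emph{charge} for each maximal run of active sites, except a run containing $N+1$;
\item a finite list of blocks at vertices.
\end{itemize}
For $Sp$ we require site $N+1$ to be idle, and regard its run as infinite.

Take the maximal idle runs $[i,i']$ in decreasing order, starting from $1\in M$. For each run, apply first $\ell_1^+\cdots\ell_{i'}^+$ (omitted if the run is infinite), and then $\prod_{j<i}(\psi_j^++t\psi_j^-)$ with a new variable $t$. The charges specify a monomial in these variables. Let $\Omega$ be its coefficient. In these products $\ell_j$ and $\psi_j$ may be replaced by the vectors $e_a\pm e_{-a}$, up to a constant, so $\Omega\in M$. Let $A$ be the result of applying the blocks to $\Omega$, in order of increasing center.

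We expand $A$ by sweeping from left to right.

\medskip\noindent\emph{The axis.} Formula (\ref{psi}) gives the expansion of $\Omega$. Call a site \emph{level} if exactly one of its two modes is occupied, and label it $H$ otherwise. Idle sites are level. The active level sites come in adjacent pairs, called \emph{dimers}; a dimer \emph{at $j$} consists of sites $j$ and $j+1$. The charge fixes the number of occupied modes in a run, and all configurations obeying these rules occur.

Up to a nonzero constant, the weight of a configuration is the product of the following factors. A level site $j\le N$ gives $z_jz_{j-1}p_{w_j}^{-1/2}$, and a level top site gives $z_N$. A dimer at $j$ gives $z_j^{-2}$, and a pair of idle sites $j,j+1$ gives $z_j^{-1}$.

\medskip\noindent\emph{The blocks.} For $m=\frac12,1,\frac32,\dots$ in turn, apply the blocks centered at $m$, and then cross the faces centered at $m$. A block $\omega_{I,s}$ kills a basis vector unless exactly $s$ of the first $|I|$ modes are occupied. In that case it complements these modes and multiplies by $\sqrt{p_I}$. We say that the block \emph{pins} the height of $I$.

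\medskip\noindent\emph{The faces.} Crossing a face replaces its left corner by its right corner in the chain. This rotates two modes, and the cosine of the rotation is $a_v/\sqrt{p_{\rm left}p_{\rm right}}$. We label the face according to the occupation numbers of these modes:
\begin{center}
\begin{tabular}{c|l|c}
label & occupation numbers & weight\\\hline
$H$ & equal & $1$\\
$V$ & different, and exchanged & $\sqrt{p_{\rm top}p_{\rm bottom}/p_{\rm left}p_{\rm right}}$\\
$C$ & different, and kept & $a_v/\sqrt{p_{\rm left}p_{\rm right}}$
\end{tabular}
\end{center}
For blocks and faces, the omitted constants have modulus one.

\medskip
A \emph{state} of the datum is one complete history of occupation numbers. It contributes a \emph{monomial}
\[
\textstyle\prod p_u^{n_u}\prod z_j^{n_j}\prod a_v^{\ep_v}\cdot(\text{a basis vector of the final frame}).
\]
Here $\ep_v=1$ if $v$ is labeled $C$, and $\ep_v=0$ otherwise. Let $c_u$ be the number of blocks at $u$. Let $c_j$ be the number of blocks at $z_j$, decreased by one if sites $j$ and $j+1$ are both idle. Then
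\begin{equation}\label{exponents}
\begin{aligned}
2n_u&=c_u+[\text{upper}=V]+[\text{lower}=V]-[\text{left}\ne H]-[\text{right}\ne H],\\
n_j&=c_j+[j\text{ level}]+[j+1\text{ level}]-2[\text{dimer at }j]-[v_j\ne H].
\end{aligned}
\end{equation}
Brackets are indicator functions, absent faces are omitted, and site $j$ counts as the left face of $w_j$.

Say that a face \emph{contains} its top and bottom corners if it is labeled $V$, and its left and right corners if it is labeled $H$. At an interior regular vertex, (\ref{exponents}) reads
\begin{equation}\label{contains}
2n_u+2=c_u+\#\{\text{faces containing }u\}.
\end{equation}

Compare the two modes on either side of $u$ just after its left face and just before its right face. This shows that $2n_u$ is even at interior vertices. On the boundary, it shows that $2n_u$ is odd exactly when those two modes end with different occupation numbers. From now on, monomials are required to satisfy these parity conditions.

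Running the sweep backwards gives two facts.
\begin{itemize}
\item[(S1)] A state of a given datum is determined by its final basis vector and the $\ep_v$.
\item[(S2)] Take any monomial. Label its faces with $\ep_v=0$ as $H$ or $V$, and declare each site to be $H$, in a dimer, or idle, compatibly with the top site. Define $c_u$ and $c_j$ by (\ref{exponents}). Suppose that all these numbers are nonnegative, except that $c_j=-1$ is allowed between two idle sites. Then the labeling is a state of a datum.
\end{itemize}

Monomials are linearly independent. The words in the standard modules are of the form $A$, so every element of $M_N$ is a finite combination of monomials. This is its \emph{Laurent expansion}. It has \emph{at most simple poles} if all exponents at interior vertices are at least $-1$.

Suppose $F\in M_d$. In this situation we always take $N\ge d+6$. Call a vertex or face \emph{outer} if its right endpoint exceeds $d$, and call the sites $j>d$ outer. The expansion of $F$ is obtained from its \emph{inner} expansion, for the window $d$, by summing over the states of the outer faces and sites. No outer blocks occur. As in (S1), each monomial of $F$ determines its outer labels.

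\subsection{Positivity}

\begin{lem}\label{lem:unip}
$\Omega$ is a linear combination of special unipotent representations. They are attached to the partition having the parts $2i-1$ and $2i'-1$ for each idle run $[i,i']$, and only $2i-1$ for an infinite run.
\end{lem}

\begin{proof}
Allow the indices $a$ in the factors $e_a\pm e_{-a}$ of $\Omega$ to be arbitrary integers. The resulting coherent family is alternating under $\prod W(C_{i-1})\times\prod W(D_{i'})$. By (D), the top-dimensional part of its associated cycle has nonzero polynomial multiplicities. Being alternating, they have degree at least
\[
D=\textstyle\sum(i-1)^2+\sum i'(i'-1).
\]
So every constituent has Gelfand--Kirillov dimension at most $|\Delta_+|-D$. The Barbasch--Vogan dual of the stated partition has columns $2(i-1)$ and $2i'$, and its dimension is $2(|\Delta_+|-D)$. Hence the annihilators of the constituents are maximal.
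\end{proof}

\begin{prop}\label{prop:basic}
Suppose sites $1,\dots,N$ are idle, and there is a block of each size $1,\dots,2N$. Then $A$ is zero or a multiple of an irreducible $A_{\mathfrak q}(\lambda)$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:unip}, $\Omega$ is a multiple of a trivial representation. The group is trivial for $Sp$, and is $SO^*(2N)$ or $SO^*(2N+2)$ for $SO^*$. The Richardson orbit of the Levi subgroup therefore has all parts even, or all parts odd. Its parts are distinct, apart from a possible repeated $1$. It is an even orbit, and our Levi subgroup is its Jacobson--Morozov Levi subgroup, so the moment map is birational. Its closure is normal by \cite{KrP}. Now apply (C).
\end{proof}

Take a monomial with large exponents. Label its faces $V$ or $C$, and make sites $1,\dots,N$ idle. Then (S2) gives a datum in which every height is pinned, so there is only one state. Thus the monomial is a multiple of an irreducible representation.

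We normalize monomials so that, after multiplication by large powers of the $p_u$ and $z_j$, they \emph{are} irreducible representations. Since the constants for blocks and faces have modulus one, multiplication by $p_u$, $z_j$ and $a_v$ is then given formally by (\ref{relations}). It follows that:
\begin{equation}\label{positive}
\text{the Laurent expansion of a module has nonnegative coefficients.}
\end{equation}

The same argument shows that a monomial is irreducible if some of its axis exponents, or one regular exponent, are merely nonnegative.

\subsection{Flips}

Call a vertex \emph{negative} in a monomial if its exponent is $-1$.

The \emph{flip} at a negative interior regular vertex $u$ changes $\ep_v$ on each face at $u$. When $\ep_v$ goes from $0$ to $1$, we also divide by $\sqrt{p_{u'}p_{u''}}$, where $u',u''$ are the corners of $v$ adjacent to $u$. When it goes from $1$ to $0$, we multiply by this factor. The flip is an involution.

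At a negative $z_j$ there are two flips. One is multiplication by
\[
y_j=a_{v_j}/(z_{j+1}z_{j-1}),
\]
with $a_{v_j}^2$ replaced by $p_{w_j}p_{w_{j+1}}$. The other is its inverse. We call them \emph{opening} and \emph{closing}. Opening lowers $n_{j\pm1}$ by one, and closing raises them.

In a state, a regular vertex is negative exactly when it is unpinned and all its neighbors have the same height. The flip moves its height to the other side. An axis vertex $z_j$ is negative exactly when it is unpinned, $v_j$ is not $H$, and sites $j,j+1$ form a dimer or are both $H$. Opening turns the dimer into two $H$ sites of opposite sign, and closing does the reverse. These descriptions also define flips of states at boundary vertices. Flips at vertices with right endpoint greater than $d+1$ involve only outer data, so they preserve the coefficients of every $F\in M_d$.

\begin{lem}\label{lem:polar}
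Let $F\in M_N$ have at most a simple pole at an interior vertex. If the vertex is regular, the coefficients of the polar part are invariant under the flip. If it is $z_j$, the polar part is divisible by $1+y_j$.
\end{lem}

\begin{proof}
The coordinates of $F$ in the final frame are regular along the divisor $p_u=0$, respectively $z_j=0$. So the residue vanishes there. We determine the relations among the monomials on this divisor.

On $p_u=0$, solve for the $x_{ab}$ one at a time as before. At the upper face of $u$, use $p_{\rm top}$, which has become linear in the new variable. A dimension count shows that the other $p$'s and $z$'s remain algebraically independent. For the faces at $u$, the square $a_v^2$ has become a monomial. These monomials satisfy exactly one relation modulo squares, and the other $a_v^2$ remain distinct irreducible binomials. By the second formula in (\ref{relations}), the one resulting relation says that a monomial plus its flip is zero.

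On $z_j=0$, (\ref{relations}) gives $a_{v_j}^2=p_{w_j}p_{w_{j+1}}$ and $y_j=-1$. Solving for the $x_{ab}$ in order shows that the other $p$'s and $z$'s can be prescribed generically, subject only to $y_j^2=1$. The other $a_v$ remain independent square roots.
\end{proof}

Suppose $X$ is negative at a regular vertex $u$, its other exponents are large, and $X'$ is its flip. Label the faces at $u$ so that none contains $u$. Then (S2) and Proposition~\ref{prop:basic} show that
\begin{equation}\label{pair}
X+X'\ \text{ is an irreducible representation.}
\end{equation}

Next let $J$ be a set of interior axis indices, no two consecutive. Suppose $F$ has at most simple poles. The part of $F$ that is negative at every $z_j$, $j\in J$, has the form $\prod_{j\in J}(1+y_j)\cdot F_J$.

\begin{lem}\label{lem:cubes}
If $F$ is a module, then $F_J$ has nonnegative coefficients. If moreover $F$ is irreducible, has a pole at every $z_j$ with $j\in J$, and has large exponents elsewhere, then $F_J$ is a single monomial with coefficient one.
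\end{lem}

\begin{proof}
Multiplying by $p$'s and $z$'s, we may assume that the exponents outside $J$ are large. Take $J'\subset J$ and a monomial $Y$ with $n_j\ge0$ for $j\in J$, with $n_j=\ep_{v_j}=0$ for $j\in J'$, and with large exponents elsewhere. Apply $\prod_{j\in J'}\one_j[\frac32]$ to $Y$, followed by any square-free product of the $a_{v_j}$, $j\in J'$. This gives a module whose quotient $F_{J'}$ is one monomial, and every suitable monomial arises in this way.

By (\ref{positive}) and Lemma~\ref{lem:polar}, one constituent of this module carries the whole polar part along $J'$. By descending induction on $|J'|$, these irreducible constituents span all the elements under consideration. Hence every constituent of $F$ is one of them.
\end{proof}

\begin{lem}\label{lem:connected}
Any two states of a datum are joined by flips.
\end{lem}

\begin{proof}
During the sweep, the heights around an unpinned vertex, or around a face, change only by maps $h\mapsto\pm h+\text{const}$. These maps are the same for both states. So each vertex whose height differs in the two states has a direction in which it should move. It suffices to find one that can move in its direction.

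Suppose $x$ should move up but cannot. Then it is \emph{blocked} in one of two ways. Either it has a neighbor whose height is lower by one, or $x=z_j$ and $z_{j\pm1}$ is the center of a dimer at the same height.

In both cases the blocking vertex should also move up. This is clear in the first case. In the second, the height of an axis vertex modulo $4$ decides whether it is the center of a dimer. If the target height of $z_j$ is two higher, then $z_j$ is a center in the target, so $z_{j\pm1}$ has that same height. If it is at least four higher, then $z_{j\pm1}$ must rise by at least two.

If no vertex can move, there is a closed walk in which each vertex is blocked by the next. Suppose its rightmost vertex lies in a column $m\ge\frac32$. The two neighbors of this vertex on the walk have heights differing by two. So they are the top and bottom corners of its left face, and we may replace it by the left corner of that face.

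Repeating this, we obtain a closed walk among the $z_j$ and $w_j$. Their heights are all measured in the initial chain. Count the center of a dimer as lower by $\frac12$. Then the height strictly decreases along the walk, which is impossible.
\end{proof}

\begin{prop}\label{prop:A}
Suppose a datum has a state, and $A\in M_d$. Then, suitably scaled, $\Omega$ is a special unipotent representation, and $A$ is an irreducible unitary representation of the form in Theorem~\ref{thm:main}. The expansion of $A$ is the sum of its states, each with coefficient one.
\end{prop}

\begin{proof}
By (S1) and Lemmas~\ref{lem:polar} and~\ref{lem:connected}, an element of $M_d$ supported on the states of one datum has constant coefficients. In particular, we may scale $\Omega$ to be the sum of its states. Then $\sigma\Omega$ is a module, where $\sigma$ is a large product of all $p_u$ and $z_j^2$.

Write $\Omega=\sum m_i\pi_i$ as in Lemma~\ref{lem:unip}. By (D), the $\pi_i$ have distinct associated varieties. These are real forms of a complex orbit all of whose columns have even length. The associated variety of $\sigma\rtimes\pi_i$ is obtained in stages, by inducing with zero orbits of groups $GL(a,\HH)$. Each stage adds two boxes to each of the first $2a$ rows, with no collapse, so the induction is birational \cite{Na}. A real point of the induced orbit therefore has a unique preimage, which is real and determines the real inducing orbit.

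Thus the associated cycles of the $\sigma\rtimes\pi_i$ have no component in common. Since $\sigma\Omega$ is a module, all $m_i\ge0$. By (\ref{positive}), each $\pi_i$ that occurs is supported on the states of $\Omega$, so it is a multiple of $\Omega$. An irreducible module has a coefficient equal to one, coming from a Langlands constituent after multiplication by $\sigma$. Hence $\Omega$ is a single $\pi_i$.

By (C), $\pm A$ is a unitary module. Its coefficients have modulus one, because this holds for $\Omega$, the blocks and the faces. So it is the sum of its states. Each of its constituents is an integer multiple of this sum, so it is irreducible.
\end{proof}

\section{Unitary representations have simple poles}\label{sec:poles}

\begin{prop}\label{prop:poles}
If $\pi$ is irreducible and unitary with real infinitesimal character, then $\pi_\Z$ has at most simple poles.
\end{prop}

By (A), the operators $p_u$, $z_j$ and $a_v$ act only on the integral part of a representation. Expansions and poles below refer to that part.

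Suppose $\pi$ has a pole of order at least two at some interior vertex. The operators $p_u$ and $z_j^2$ are unitary inductions. Applying them and passing to a summand, we may assume that the exponents at all other vertices are large.

\subsection{Regular vertices}

Let $u$ be regular, and write $u$ also for the Speh representation attached to it. For a module $Y$, let
\[
J_Y(s):u[s]\rtimes Y\longrightarrow u[-s]\rtimes Y
\]
be the standard intertwining operator. Call $Y$ \emph{scalar} if the leading coefficient of $J_Y$ at $s=0$ is a scalar.

Suppose $\delta$ is a representation of $GL(k,\HH)$ such that $u\times\delta$ is irreducible. Then $J_{\delta\rtimes Y}$ is obtained by composing the operator induced from $J_Y$ with two operators for general linear groups. Their leading coefficients are invertible, and their product is a scalar. By naturality:
\begin{equation}\label{inherit}
\text{if $Y$ is scalar, so is every constituent of $\delta\rtimes Y$.}
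\end{equation}
By (B), this applies to every $p_{u'}$, $z_j$ and $a_v$.

For imaginary $s$, the operator $J_\pi(s)^*J_\pi(s)=J_\pi(-s)J_\pi(s)$ is a scalar. Since $\pi$ is unitary, the leading coefficient of $J_\pi$ is a multiple of a unitary operator. So $u\rtimes\pi$ is a direct sum of irreducibles on which this coefficient acts by nonzero scalars. The same factorization, with $\delta=u$, shows that each of these summands is scalar. One of them still has a pole at $u$.

Multiplying further by $p_u$ and using (\ref{inherit}), we find a scalar irreducible with a simple pole at $u$. By Lemma~\ref{lem:polar} and (\ref{pair}), it is a flip pair $X+X'$. Multiplication by $a_v$, for a face $v$ at $u$, gives one regular monomial together with the flip pair in which $\ep_v$ has been changed. So we may pass to a pair of the form
\[
Y=u[1]\rtimes Z .
\]
Here $Z$ is irreducible, and its integral part is a monomial with $n_u=0$ and with $\ep_v=0$ on the faces at $u$. We show that $Y$ is not scalar.

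Let $R(s):u[s]\times u[1]\to u[1]\times u[s]$ be the intertwining operator. Up to a scalar function,
\[
J_Y(s)=R(-s)^{-1}\circ J_Z(s)\circ R(s).
\]
The module $Z$ is scalar, because $u\rtimes Z$ is irreducible. The module $u\rtimes Y$ has two constituents, and by (B) they lie in layers of opposite parity for $R$ at $s=0$.

Let a $K$-type have multiplicities $m$ and $m'$ in these two constituents. If $Y$ were scalar, taking determinants on this $K$-type would give
\begin{equation}\label{det}
\kappa^{m+m'}=(-1)^m,
\end{equation}
with $\kappa$ independent of the $K$-type.

The Langlands parameters of the two constituents have different discrete parts, by (\ref{Tsystem}). So their lowest $K$-types are different. One of these has $(m,m')=(0,1)$ or $(1,0)$, which forces $\kappa=1$ or $\kappa=-1$ respectively. The other then has $m=1$ or $m'=1$ respectively, and violates (\ref{det}). This proves the proposition at regular vertices.

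\subsection{Axis vertices}

Let $\pi$ have a pole of order $r\ge2$ at $z_j$. Take $s$ and $s'$ close to $\frac12$, both on the same side of it. By (A) and (B), the module
\[
\one_j[s]\times\one_j[s']\rtimes\pi
\]
is irreducible. For $s'=s$ it is unitarily induced from a complementary series. It is therefore unitary for all such $s'$.

Let $s'\to\frac12$. We find that $\one_j[s]\rtimes\Pi$ is unitary for every constituent $\Pi$ of $z_j\pi$, and for $s$ on \emph{either} side of $\frac12$. Choose $\Pi$ with a pole of order $r-1$. If $r>2$, replace $\pi$ by $\one_j[s]\rtimes\Pi$ and repeat. Thus we may assume that $\Pi$ has a simple pole.

Unitarity on both sides of $\frac12$ means that all Jantzen layers of $\one_j[s]\rtimes\Pi$ at $s=\frac12$ have the same parity. We show that they do not.

For a module $Y$, let $D(Y)=\sum_i i\cdot[\text{layer }i]$ be the Jantzen sum of the standard intertwining operator on $\one_j[s]\rtimes Y$ at $s=\frac12$. It is additive in $Y$. Suppose $\delta\times\one_j[\frac12]$ and $\delta\times\one_j[-\frac12]$ are irreducible. Factoring the operator gives
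\[
D(\delta Y)=\delta D(Y)+c\,\delta z_jY,
\]
with $c$ depending only on $\delta$. By (B), this applies to every $p_u$, $z_i$ and $a_v$.

For a monomial $X$ with large exponents, $z_jX$ is irreducible, so $D(X)=d(X)z_jX$ for an integer $d(X)$. The last formula extends $d$ to all monomials, in such a way that $D$ is computed term by term. It also shows that multiplication by $a_{v_j}$ shifts $d$ by a constant.

Take $Y=\one_j[\frac32]\rtimes Z$, where $Z$ has $n_j=\ep_{v_j}=0$. The intertwining operator has three factors. The only one that is not invertible at $s=\frac12$ is the operator on $\one_j[\frac32]\times\one_j[-s]$. Its two layers have opposite parity by (B). Hence $d(Xy_j)-d(X)$ is odd for the two monomials of $Y$. Multiplying by $a_{v_j}$ gives the same conclusion when $\ep_{v_j}(X)=1$.

By Lemma~\ref{lem:cubes}, the polar part of $\Pi$ is $X+Xy_j$ for one monomial $X$. So $z_jX$ and $z_jXy_j$ are constituents of $z_j\Pi$ of multiplicity one, and they lie in layers of opposite parity. This contradiction proves Proposition~\ref{prop:poles}.\hfill$\square$

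\section{Proving the classification}\label{sec:class}

Call $F\in M_d$ \emph{thin} if it has at most simple poles, and if $F$ and all the $F_J$ with $J\subset[1,d+1]$ have nonnegative integer coefficients. By Lemma~\ref{lem:cubes}, a module with at most simple poles is thin.

\begin{prop}\label{prop:thin}
If $F\neq0$ is thin, there is a datum with a state such that $F-A$ is thin.
\end{prop}

We first explain how to move around among the monomials of $F$. We then label one extreme monomial, row by row from the top.

\subsection{Following flips}

By Lemma~\ref{lem:polar}, regular flips preserve the set of monomials of $F$. At a negative $z_j$, at least one of the two flips leads to a monomial of $F$. There are finitely many monomials, and no interior exponent is below $-1$. This gives three rules.

\begin{itemize}
\item[(R1)] If two adjacent regular vertices are negative, their two common faces do not have $\ep=(0,1)$. Otherwise both vertices stay negative as we flip them alternately, and the exponent of a neighboring vertex changes without bound.
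\item[(R2)] If $z_j$ and $z_{j\pm1}$ are negative, then $z_j$ cannot be opened.
\item[(R3)] If $z_j$ and one of $w_j,w_{j+1}$ are negative, then $\ep_{v_j}=1$, since otherwise flipping $w$ gives $n_j=-2$. Moreover $z_j$ cannot be closed, since closing leaves both vertices negative with $\ep_{v_j}=0$.
\end{itemize}
In particular, the hypotheses of (R2) and (R3) never hold at the same $z_j$.

The \emph{default labeling} of a monomial gives the label $V$ to every face with $\ep_v=0$, and makes every site $j\le N$ level. Let $g_u$ be the resulting value of $c_u$. For interior $u$,
\[
g_u=2n_u+\ep_{\rm upper}+\ep_{\rm lower},
\]
where we set $\ep_{\rm lower}=1$ in the first row. In each row, add up the numbers $g_u$ and $n_j$. Order the monomials lexicographically by these sums, starting from the top row.

Every inner monomial has a \emph{standard} extension, in which the outer heights are constant along columns. In it, no outer face and no outer site $j\le N$ is labeled $H$. For $SO^*$, the outer active sites are paired into dimers, with the top site left over if necessary.

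Fix the state of the top site in one standard monomial of $F$. Among the monomials of $F$ with this top state, let $X_0$ be maximal.

Then $X_0$ is standard. Indeed, the highest outer label $H$ would lower the row of its top corner, and no higher row. If some outer site is $H$, this row lies above all inner vertices, so $X_0$ would be smaller than the chosen standard monomial. If only faces are $H$, then $X_0$ would be smaller than the standard extension of its own inner part.

Maximality has two further consequences.
\begin{itemize}
\item[(M1)] A negative regular vertex of $X_0$ has $\ep_{\rm upper}=1$. Otherwise its flip raises $g$ at the top corner of the upper face.
\item[(M2)] A negative $z_j$ of $X_0$ cannot be closed, since that raises $n_{j+1}$.
\end{itemize}

We now give each negative $z_j$ a \emph{direction}, either opening or closing, as we flip away from $X_0$. Initially every direction is opening. A flip at $z_j$ reverses its own direction. When a flip at a neighboring vertex makes $z_j$ negative, it gets the direction allowed by (R2) or (R3). Otherwise directions do not change. For $j>d+1$, we use the direction prescribed by the outer labels.

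\begin{lem}\label{lem:follow}
Let $X$ be reached from $X_0$ by flips in these directions. Let $J\subset[1,d+1]$ be a set of indices of negative axis vertices, no two consecutive. Then the cube spanned by the directed flips at $J$ is one of the terms of $\prod_{j\in J}(1+y_j)F_J$. In particular, $X$ is a monomial of $F$.
\end{lem}

\begin{proof}
The monomial $X_0$ lies in some such cube, and by maximality all its directions are opening. Now suppose $X$ arises from an earlier monomial by a flip at $x$. Let $J_0\subset J$ index the vertices that are not neighbors of $x$, where $z_{j\pm1}$ count as neighbors of $z_j$.

First we treat $J_0$. If $x=z_i$ with $i\le d+1$, use the earlier cube for $J_0\cup\{i\}$. Otherwise the flip commutes with the $y_j$ for $j\in J_0$, and it preserves $F_{J_0}$, by Lemma~\ref{lem:polar} or because it involves only outer data. In either case the cube for $J_0$ at $X$ occurs.

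Since $F_J\ge0$, this cube is a face of some cube for $J$. The remaining vertices of $J$ have just become negative, so their directions are forced by (R2) and (R3).
\end{proof}

\subsection{The labeling}

Start with the default labeling of $X_0$, and treat the rows from the top down. The rules below reproduce the standard labels on the outer part, so we need only examine what happens next to and below it.

\medskip\noindent\emph{At a regular vertex $u$.} Let $T$, $L$ and $R$ indicate whether its upper, left and right faces are already labeled $H$. Put
\[
c^0(u)=g_u+T-L-R .
\]
If $c^0(u)<0$, we \emph{mark} $u$ and label its lower face $H$, which increases $c_u$ by one.

\medskip\noindent\emph{At $z_j$.} Let $R_j$ indicate whether $v_j$ is $H$, that is, whether $w_{j+1}$ is marked. Site $j+1$ is either $H$, or in a dimer with site $j+2$, or else we call it \emph{free}. Put
\[
c^0_j=n_j-1-R_j+[\text{site }j+1\text{ is }H].
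\]
If $c_j^0=-2$, we put a dimer at $j$. If $c_j^0=-1$ and site $j+1$ is not free, we label site $j$ with $H$. In all other cases site $j$ is free. Sites that remain free will be the idle ones.

\medskip
To apply (S2), we prove the following by descending induction on the row.
\begin{itemize}
\item[(i)] A marked vertex has $c^0(u)=-1$ and $\ep_{\rm lower}=0$.
\item[(ii)] If $n_j=-1$, then $c^0_{j+1}\ge0$. In particular, site $j+1$ is free.
\item[(iii)] We have $c_j^0\ge-2$, with equality only if site $j+1$ is free.
\item[(iv)] When a dimer is put at $j$, the higher labels can be adjusted so that $c_{j+1}\ge0$.
\end{itemize}

\medskip\noindent{\bf Proof of (i) when $T=1$.} Here $\ep_{\rm upper}=0$, so (M1) gives $n_u\ge0$ and $c^0(u)\ge\ep_{\rm lower}+1-L-R$. Thus $u$ is marked only if $\ep_{\rm lower}=0$ and $L=R=1$, and then (i) holds. In that case the regular lower neighbors of $u$ again have $T=1$.

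\medskip\noindent{\bf Proof of (i) when $T=0$.} We define the \emph{ancestors} of $u$ recursively. They include the following vertices, together with their own ancestors.
\begin{itemize}
\item Each marked upper neighbor of $u$. It has $T=0$, by the previous paragraph.
\item The vertex $z_j$, if $u=w_j$ and site $j$ is $H$. Here $R_j=0$. By (ii), site $j+1$ is then in a dimer, and $n_j=0$.
\item In that last case, also $z_{j+1}$, and also $w_{j+2}$ if it is marked. The vertex $w_{j+2}$ has $L=0$, so it has $T=0$.
\end{itemize}

Flip the ancestors in descending order. We show as part of the induction that each is negative when its turn comes, and that each regular one then has $\ep_{\rm upper}=1$.

First consider the axis. The center $z_{j+1}$ of a dimer is either negative from the start, or is made negative by the flip at $w_{j+2}$. Its direction is opening, by (M2) or (R3). Opening it makes $z_j$ negative, with direction closing by (R2).

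Now consider $u$. Each flip at an upper neighbor changes a side face of $u$ from $\ep=0$ to $\ep=1$, and toggles its upper face. This decreases $2n_u+\ep_{\rm upper}$ by one. Closing $z_j$ has the same effect on $u=w_j$. No other flip in the sequence affects $n_u$ or $\ep_{\rm upper}$. So after the ancestors have been flipped,
\[
2n_u+\ep_{\rm upper}+\ep_{\rm lower}=c^0(u).
\]

If $c^0(u)<0$, then $u$ is now negative. Suppose $\ep_{\rm upper}=0$. If $L=R=0$, this contradicts (M1). Otherwise an upper neighbor has been flipped and is still negative, which contradicts (R1) or (R3). So $\ep_{\rm upper}=1$. This forces $c^0(u)=-1$ and $\ep_{\rm lower}=0$.

\medskip\noindent{\bf Proof of (ii).} Let $n_j=-1$. The direction of $z_j$ is opening, so $n_{j+1}\ge0$ by (R2). If $n_{j+1}=0$, open $z_j$ and then close $z_{j+1}$. This raises $n_{j+2}$, contrary to the maximality of $X_0$. So $n_{j+1}\ge1$.

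The only remaining way to have $c^0_{j+1}<0$ is that $n_{j+1}=1$, $w_{j+2}$ is marked, and site $j+2$ is not $H$. Then $w_{j+2}$ has $T=0$. Flip it after its ancestors, and then open $z_j$. Now $z_{j+1}$, $z_j$ and $w_{j+2}$ are all negative, which is excluded by (R2) and (R3).

\medskip\noindent{\bf Proof of (iii).} Suppose $c^0_j\le-2$ and $R_j=0$. Then $n_j=-1$ and $c_j^0=-2$. By (ii), both (iii) and (iv) hold, with no adjustment.

So suppose $c^0_j\le-2$ and $R_j=1$. Site $j+1$ is not $H$, by (ii). Hence the marked vertex $w_{j+1}$ has $T=0$, that is, $R_{j+1}=0$. Flip $w_{j+1}$ after its ancestors. This lowers $n_j$ by one, so originally $n_j=0$ and $c_j^0=-2$. It also raises $n_{j+1}$ by one. Now open $z_j$, and call the resulting monomial $Y$. In $Y$, the vertex $z_j$ is negative, $\ep_{v_{j+1}}=0$, and $n_{j+1}$ has its original value.

Suppose site $j+1$ is in a dimer with site $j+2$. Then $n_{j+1}=-1$. We may close $z_{j+1}$, flip $w_{j+1}$, and open $z_j$. This restores the exponents of these three vertices and the values of $\ep_{v_j}$ and $\ep_{v_{j+1}}$, but raises $n_{j+2}$. It can therefore be repeated indefinitely, which is impossible. So site $j+1$ is free.

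\medskip\noindent{\bf Proof of (iv).} We continue with $Y$, and assume $c_{j+1}=-1$. Then site $j+2$ is free, and $n_{j+1}=0$ in $Y$. Carry the labels of the higher rows along the flips to $Y$. There $v_{j+1}$ is labeled $H$.

Let $u_0=w_{j+2}$, and let $u_{i+1}$ be the upper right neighbor of $u_i$. Neither the left nor the lower face of $u_0$ contains it. By (\ref{contains}), there are three possibilities:
\begin{enumerate}
\item $c_{u_0}\ge1$;
\item $u_0$ is negative;
\item $c_{u_0}=0$, the upper face of $u_0$ is $V$, and its right face is $H$.
\end{enumerate}
In the third case, neither the left nor the lower face of $u_1$ contains $u_1$. So the same three possibilities apply to $u_1$, and so on. The process stops at some $u_t$, because $Y$ has no face labeled $H$ with right endpoint beyond $d+2$.

Suppose $u_t$ is negative. Flipping it makes $u_{t-1}$ negative, and so on down to $u_0$. Flipping $u_0=w_{j+2}$ then makes $z_{j+1}$ negative. Since $z_j$ is still negative, this contradicts (R2) and (R3).

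Hence $c_{u_t}\ge1$. Relabel site $j+2$ and the upper faces of $u_0,\dots,u_{t-1}$ as $H$. By (\ref{exponents}), this raises $c_{j+1}$ to $0$, lowers $c_{u_t}$ by one, and raises $c$ by one at the upper left neighbor of $u_t$. All other values of $c$ are unchanged.

It may happen that $t\ge1$ and $c_{j+2}=-1$, which is no longer allowed. In that case repeat the relabeling, starting from $w_{j+3}$, along the upper left neighbors of $u_1,\dots,u_t$. All but the last of these have right face $H$, so each has upper face $V$ unless it has $c\ge1$. The last has $c\ge1$. The new ray is therefore shorter, and the repetition stops.

Finally, carry the labels back to $X_0$. This is legitimate because, in a labeling with $c_u\ge0$, no face contains a negative vertex $u$, and because the relabeled sites were free and took no part in the flips. The labels adjacent to the rows still to be treated are unchanged. This proves (iv).

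\subsection{Conclusion}

\begin{proof}[Proof of Proposition~\ref{prop:thin}]
By (i)--(iv) and (S2), $X_0$ is a state of a datum. Since monomials are homogeneous, the corresponding $A$ has the same infinitesimal character as $X_0$, so it lies in $M_d$.

Every negative $z_j$ of $X_0$ is the center of a dimer, by (ii). So its flip in the datum is an opening, as its direction prescribes. The states of the datum obey (R2) and (R3), so the flips of the datum continue to follow the directions.

By Lemmas~\ref{lem:connected} and~\ref{lem:follow}, every state of the datum is a monomial of $F$, and every term of $A_J$ occurs in $F_J$. The coefficients of $A$ and $A_J$ are one, by Proposition~\ref{prop:A}. Hence $F-A$ is thin.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main}, \ref{thm:part} and~\ref{thm:poles}]
Let $\pi$ be irreducible, with integral infinitesimal character and at most simple poles. Then $\pi$ is thin. Repeated use of Proposition~\ref{prop:thin} writes it as a sum of elements $A$. Each of these is irreducible by Proposition~\ref{prop:A}, so there is only one. Thus $\pi$ is unitary, and has the form in Theorem~\ref{thm:main}.

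Together with Proposition~\ref{prop:poles}, this proves Theorems~\ref{thm:part} and~\ref{thm:poles}, and the ``only if'' part of Theorem~\ref{thm:main}. The ``if'' part is (C).
\end{proof}

\end{document}
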